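\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathsf P}
\newcommand{\EE}{\mathsf E}
\newcommand{\e}{\varepsilon}
\newcommand{\Cr}{\mathrm{Cr}}
\newcommand{\Ca}{\mathrm{Ca}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}
\title{\bf The high temperature Ising model\\ on the triangular lattice\\ has SLE$_6$ as its scaling limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Give independent fair spins to the clusters of a subcritical Fortuin--Kasteleyn (FK) configuration with $q\ge1$ on the triangular lattice. We prove that crossing probabilities converge to Cardy's formula, even conditionally on the FK configuration. For $q=2$ this is the Ising model, and we deduce that its Dobrushin interface converges to SLE$_6$ for every $\beta<\beta_c$.

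The proof needs neither positive association nor rotational symmetry of the bond configuration. It gives Cardy's formula, up to a linear map, for a large class of ergodic divide and colour models.
\end{abstract}

\section{Introduction and motivation}

Seen from far away, the spin clusters of the zero field Ising model on the triangular lattice $\T$ should be indistinguishable from critical percolation clusters whenever $\beta<\beta_c$. More precisely, crossing probabilities should obey Cardy's formula and interfaces should converge to SLE$_6$. This is the ferromagnetic $n=1$ case of the conjecture on the dense phase of the loop $O(n)$ model \cite{Sm06}. At $\beta=0$ both statements are theorems \cite{Sm01,CN}, and extensions are known for some specially designed dependent models \cite{CNS,BCL}.

B\'alint, Camia and Meester \cite{BCM10} gave each FK cluster spin $+1$ with probability $r$, and proved that a sharp percolation transition takes place at the Ising value $r=1/2$. They had treated Bernoulli clusters in \cite{BCM09}, where they conjectured the same for all cluster weights $q$, together with a percolation scaling limit (Conjectures 1.7 and 1.9 there). These results locate the critical point but do not determine its universality class. Here we determine it, by proving Cardy's formula for all $q\ge1$ and convergence to SLE$_6$ for the Ising model.

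The closest earlier work is OpenAI's proof of Cardy's formula for Voronoi percolation \cite{OAI}. From it we take an exact orthogonality relation valid on every triangulation, the notion of a rim, the observation that stationarity makes certain sums over large closed rims small, and the construction of Smirnov's observable from one outer triangle. Feng \cite{Feng} proposed to treat the Ising model by contracting its FK clusters and homogenizing along interfaces. He gives a heuristic derivation and announces a detailed proof. We also use an inequality that Li \cite{Li} derived from the orthogonality relation.

The main step in \cite{OAI} is to pass from closed rims to open arcs, and \cite{Feng} likewise calls for homogenization along arcs. We replace this step with a new argument on a cylinder, where only closed rims are needed.

\section{Main results}

Let $\nu_{p,q}$ be the random-cluster measure on $\T=\mathbb Z+e^{i\pi/3}\mathbb Z$, with $q\ge1$ and $p<p_c(q)$ (see \cite{Gr}). Given a bond configuration $\eta$, its clusters independently receive spin $+1$ with probability $r$ and spin $-1$ otherwise. Except in Corollary \ref{rc} we take $r=1/2$, and $\PP,\EE$ refer to the spins with $\eta$ fixed. The case $q=2$, $p=1-e^{-\beta}$ is the Ising model.

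Identify each site of $\T_n=n^{-1}\T$ with its hexagon. A \emph{discrete domain} is a finite union of hexagons bounded by a simple curve. A \emph{quad} is a Jordan domain with boundary points $x_1,\dots,x_4$ in cyclic order. Marked domains \emph{converge} if their boundaries converge uniformly as parametrized curves, together with the marks. For a discrete quad $Q_n$, let $\Cr(Q_n)$ be the event that a plus path in $Q_n$ joins the arcs $x_1x_2$ and $x_3x_4$. If $\Phi$ maps a quad $Q$ conformally onto an equilateral triangle with vertices $\Phi(x_1),\Phi(x_3),\Phi(x_4)$, Cardy's value is
$$\Ca(Q)=|\Phi(x_2)-\Phi(x_1)|\,/\,|\Phi(x_3)-\Phi(x_1)|.$$

\begin{Theorem}\label{cardy}
Let $q\ge1$, $p<p_c(q)$ and $Q_n\to Q$. Let $\eta$ have law $\nu_{p,q}$, or be the free random-cluster configuration in $Q_n$. Then $\PP(\Cr(Q_n))\to\Ca(Q)$ in probability. In particular, Cardy's formula holds for the Ising model at every $\beta<\beta_c$.
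\end{Theorem}

\begin{Theorem}\label{sle}
Let $\beta<\beta_c$, and let discrete domains $(\Omega_n;a_n,b_n)$ converge to a Jordan domain $(\Omega;a,b)$. Consider the Ising model in $\Omega_n$ with plus boundary condition on one arc from $a_n$ to $b_n$ and minus on the other. Its interface converges in law, uniformly up to reparametrization, to chordal SLE$_6$ in $(\Omega;a,b)$.
\end{Theorem}

Only two properties of $\eta$ matter. Write $C_v$ for the cluster of a site $v$.
\begin{itemize}
\item[(A)] The law of $\eta$ is invariant and ergodic under the translations of $\T$, and $|C_0|$ has a finite second moment.
\item[(B)] For infinitely many $n$ there is a random bond configuration on the cylinder $\T/n\mathbb Z$ whose restriction to any disc of radius $n/3$ is within total variation distance $o(1)$ of that of $\eta$, uniformly in the disc.
\end{itemize}

\begin{Theorem}\label{general}
Under (A) and (B) there is an invertible real-linear map $\ell$ such that $\PP(\Cr(Q_n))\to\Ca(\ell(Q))$ in probability whenever $Q_n\to Q$. If the law of $\eta$ is invariant under rotation by $2\pi/3$, then $\ell$ is a similarity.
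\end{Theorem}

For instance, (A) and (B) hold for a uniformly shifted doubly periodic configuration with finite clusters. So the theorem covers site percolation on the resulting periodic triangulations, a question studied in \cite{Bef}. Our estimates also extend the main theorem of \cite{BCM10} to all $q\ge1$, as was anticipated in \cite[Section 1.2]{KSL}.

\begin{Corollary}\label{rc}
Let $q\ge1$ and $p<p_c(q)$. For $r<1/2$, the size of the plus cluster of the origin has an exponential tail. For $r=1/2$ it is a.s.\ finite with infinite mean. For $r>1/2$ there is a.s.\ exactly one infinite plus cluster.
\end{Corollary}

We do not treat $q<1$ or the convergence of the full loop ensemble.

Section \ref{prelim} collects the tools and introduces a Hermitian form $D$. In Section \ref{cyl} we prove that $D$ is degenerate, and in Section \ref{proofs} we deduce the theorems.

\section{Preliminaries}\label{prelim}

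\subsection{Notation and definitions}

We write $B(x,s)$ for a disc, $A(x;s,s')$ for an annulus, and $\tau=e^{2\pi i/3}$. An \emph{environment} is a bond configuration with finite clusters on $\T_n$ or on the cylinder $\T_n/\mathbb Z$.

Contract each cluster to one of its sites. Erase everything enclosed by a loop or by two parallel edges, erase the loops, and keep one edge of each parallel class. This leaves a simple triangulation $G$ whose vertices carry independent fair spins. Monochromatic connections between the surviving clusters are unchanged. We draw each edge along a lattice path in the two clusters that it joins, and make all choices translation covariant. Each face $t$ comes from its own lattice triangle, whose centre $x_t$ we use as the location of $t$. Its perimeter $|\partial t|$ is at most $2/n$ times the total size of the three clusters at that triangle.

We always cut $G$ along one circuit (two on the cylinder) far from the region of interest, and cone each such circuit to a new vertex with a fair spin. Thus we work on finite triangulated spheres. Paths through a new vertex are given infinite diameter.

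A sequence of environments is \emph{regular} if $\sup_v|C_v|/(n+n|v|)\to0$ and, for some $K$ and all discs $B$,
$$\limsup_n n^{-2}\sum_{v\in B}|C_v|^2\le K\,\mathrm{area}(B).$$
On the cylinder this is required only in the piece that we keep. Regularity implies that $|\partial t|\to0$ uniformly on bounded sets, and that $\sum_{x_t\in B}|\partial t|^2\le C\,\mathrm{area}(B)$. Constants $c,C$ depend only on $K$ unless indicated, and inequalities concerning fixed discs are asserted for large $n$. Under (A) the rescalings of $\eta$ are a.s.\ regular, by the ergodic theorem and Borel--Cantelli. Closing bonds preserves regularity.

Let $P$ be an oriented circuit of $G$. A \emph{bypass} is a path, possibly a single edge, that joins two distinct vertices of $P$ and otherwise lies strictly on its right. We call $P$ a \emph{plus rim} if it is plus, has no plus bypass, and its right side is not a single face. A plus edge lying on no plus circuit, traversed in both directions, counts as a degenerate plus rim. Minus rims are defined symmetrically. The \emph{tags} of a rim are the faces immediately to the right of its edges. A \emph{hole} is a rim whose right side is its interior.

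We use the following facts \cite[Lemmas 2.3--2.5]{OAI}.
\begin{itemize}
\item Every non-monochromatic face is a tag of exactly one rim, through its monochromatic side.
\item The tags of a rim lie on a single interface, and an interface determines its rims. The third vertices of the tags belong to one cluster of the opposite spin, called the \emph{facing cluster}.
\item Between disjoint essential plus and minus circuits of an annulus there is an essential plus rim having the minus circuit on its right.
\end{itemize}

\subsection{Preliminary results}

We freely use the Harris and BK inequalities for $\PP$. By Harris's inequality and Strassen's theorem, fair spins can be coupled below fair spins conditioned on an increasing event. We refer to this as \emph{raising} the spins, and define \emph{lowering} similarly.

\begin{Theorem}[\cite{DRT}]\label{drt}
Let $q\ge1$ and $p<p_c(q)$. Under the wired measure in a ball of radius $k$, the centre is connected to the boundary with probability at most $e^{-c(p,q)k}$.
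\end{Theorem}

By the usual monotone coupling, a random-cluster configuration in a domain of $\T_n$, with any boundary condition, can therefore be made to agree with $\nu_{p,q}$ on a given compact subset of the interior with probability tending to one. For free boundary conditions it can also be kept below the $\nu_{p,q}$ configuration. In particular $\nu_{p,q}$ satisfies (A) and (B), the latter with a random-cluster measure on the cylinder.

Number the sides of each face $0,1,2$ in positive order. Put $Z_t(P)=\tau^j$ if $t$ is a tag of $P$ through side $j$, and $Z_t(P)=0$ if it is not a tag of $P$.

\begin{Theorem}[{\cite[Proposition 2.2]{OAI}}; see also {\cite[Proposition 2.1]{Li}}]\label{orth}
On a finite simple triangulation of the sphere with independent fair spins,
$$\EE\sum_P Z_t(P)\overline{Z_u(P)}=\tfrac34\mathbf 1_{\{t=u\}},$$
where the sum is over all rims, including degenerate ones.
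\end{Theorem}

\begin{Theorem}[{\cite[Section 3]{Li}}]\label{li}
Let $x,y$ lie on a common face of a finite simple plane graph. Make $x,y$ plus and give the other vertices independent fair spins. If $f(x)=0$ and $f(y)=1$, then a plus path joins $x$ to $y$ with probability at most $30\sum_{uv}|f(u)-f(v)|^2$, the sum being over edges.
\end{Theorem}

\begin{Lemma}\label{rsw}
In a regular sequence of environments, a fixed annulus $A(x;s,\lambda s)$ contains a plus circuit around $x$ with probability at least $c(\lambda)>0$. On the cylinder, a band of height $1/4$ contains an essential plus circuit with probability at least $c$.
\end{Lemma}

\begin{proof}
First take $\lambda$ large and consider the triangulated annulus between circuits $I,O$ close to the two circles. Reveal the plus clusters of the vertices of $I$ one by one, until one of them reaches $O$. In the unrevealed graph, attach one terminal to $I$ and one to $O$. They lie on a common face, because a crossing path has been removed. Theorem \ref{li}, with $f$ a truncation of $\log(|v-x|/s)/\log\lambda$, shows that a second crossing cluster exists with probability at most $C/\log\lambda$. Fix $\lambda=\lambda_0$ so that this is less than $1/2$.

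We now split the boundary as in \cite{GHZ}. Going around $I$, cut off shortest arcs from which a plus crossing fails to start with probability at most $1/10$. By Harris's inequality and minimality, this probability is at least $1/20$ for each arc. If there were four such arcs, then with probability at least $3/5$ they would emit crossings of alternating signs. That would give two plus crossing clusters, which is impossible. So $I$ is covered by at most four arcs, each with no plus crossing with probability at least $1/20$. By Harris's inequality, duality and symmetry, a plus circuit exists with probability at least $20^{-4}$.

For a thin annulus or a band, cover its middle curve by small overlapping discs. Surround each by a plus circuit in an annulus of ratio $\lambda_0$. The outer boundary of the union of the filled circuits contains the required circuit, and Harris's inequality applies.
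\end{proof}

Consequently a monochromatic path crosses $A(x;s,s')$ with probability at most $C(s/s')^c$, and crosses a band of height $d$ with probability at most $Ce^{-cd}$. By BK, the number of disjoint crossings of an annulus of fixed ratio has an exponential tail.

\subsection{The defect form}

Let $\mathcal L\cong\mathbb C^2$ be the space of maps $\ell(z)=\alpha z+\alpha'\bar z$. Let $d_{t,j}$ be the increment of $\ell$ along side $j$ of $t$, traversed with $t$ on the right, and put $a_t(\ell)=\frac13\sum_j\bar\tau^jd_{t,j}$. Since $\sum_jd_{t,j}=0$,
\begin{equation}\label{split}
d_{t,j}=a_t(\ell)\tau^j+\overline{a_t(\bar\ell)\tau^j}.
\end{equation}
For a function $g$ define $U_P(g)=U^\ell_P(g)=\sum_tg(x_t)a_t(\ell)Z_t(P)$, which is complex-linear in $\ell$. Theorem \ref{orth} gives
\begin{equation}\label{bessel}
\EE\sum_P|U_P(g)|^2=\tfrac34\sum_t|g(x_t)a_t(\ell)|^2 .
\end{equation}

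Assume (A), and let $g$ be bounded, compactly supported and a.e.\ continuous. By the ergodic theorem, the right side of \eqref{bessel} tends to $e(\ell)\int|g|^2$ for a Hermitian form $e$. Now restrict the left side to rims whose interface has diameter at most $k/n$. These rims have $O(k^2)$ tags, so $g$ may be treated as constant on each. By the ergodic theorem again, the restricted sum tends to $m_k(\ell)\int|g|^2$ for a Hermitian form $m_k$. The forms $m_k$ increase to a limit $m\le e$. We define the \emph{defect form}
$$D=e-m\ge0 .$$

Choose $k_n\to\infty$ slowly, and call a rim \emph{microscopic} if its interface has diameter at most $k_n/n$. Then
\begin{equation}\label{defect}
\EE\sum_{P\text{ not microscopic}}|U_P(g)|^2\longrightarrow D(\ell)\int|g|^2
\end{equation}
in probability. The left side is the right side of \eqref{bessel} minus locally determined terms. Hence \eqref{defect} holds in \emph{every} triangulated sphere that agrees with $G$ near the support of $g$. For the same reason it holds on the cylinders given by (B).

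By stationarity, the rims in $B(0,R)$ whose interface has diameter in $(k_n/n,R]$ contribute at most $C_R(m-m_{k_n})(\ell)$ to the mean of $\EE\sum_P|U_P(1)|^2$. So in the plane, for every fixed $R$,
\begin{equation}\label{closed}
\EE\sum_{\substack{P\text{ not microscopic}\\ \text{interface of }P\text{ in }B(0,R)}}|U_P(1)|^2\longrightarrow0
\end{equation}
in probability. This is the closed-sum estimate of \cite{OAI}. Passing to subsequences, we may and do treat the environments as deterministic sequences for which these limits hold.

\section{Cylinder lemmas}\label{cyl}

\subsection{Strategy of the proof of Theorem \ref{general}}

The goal of this section is the following statement, which will turn into the Cauchy--Riemann equation.

\begin{Proposition}\label{null}
Under (A) and (B), there is $\ell\ne0$ with $D(\ell)=0$.
\end{Proposition}

On a cylinder, \eqref{defect} expresses $D$ through the sums $U_P(1)$ over large rims. We show that these sums nearly vanish on contractible rims. On essential rims they are nearly constant up to sign. One linear condition on $\ell$ then kills them all.

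To compare different rims, we consider the total of $U_P$ over all large plus rims. This total is almost a sum of local terms. In the plane, \eqref{closed} shows that it does not react to a local resampling, and by locality the same is true on the cylinder. Finally, Harris's inequality lets us arrange that one or two prescribed rims are the only large ones.

Fix an integer $h\ge1$. Let $M[a,b]$ be the band of the cylinder $\T_n/\mathbb Z$ between heights $a$ and $b$, and cone off the cylinder beyond $M[-10,h+10]$. By (B) we may assume that its environment is regular. We may also assume that each of the finitely many discs of radius $1/4$ used below is a copy of a disc in a regular planar environment satisfying \eqref{closed}. Throughout, $\ell$ has norm at most one, $1/\e$ is a large integer, and $n\to\infty$ before $\e\to0$.

\subsection{Localization}

The first three lemmas hold both in the plane and on the cylinder.

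\begin{Lemma}\label{loc}
Let $k\in\{1,2\}$ and let the discs $B(x_i,7\e)$, $i\le k$, be disjoint. Let $|g_i|\le1$ be supported in $B(x_i,\e)$, and let the event $\mathcal A$ depend only on spins outside the discs $B(x_i,6\e)$. Then
$$\EE\Big[\mathbf 1_{\mathcal A}\sum_P\prod_{i\le k}\big(\e+|U_P(g_i)|\big)^2\Big]\le C\e^{2k}\,\PP(\mathcal A),$$
where the sum is over rims of diameter greater than $12\e$ with a tag in each $B(x_i,\e)$.
\end{Lemma}

\begin{proof}
By symmetry we consider plus rims. We describe the construction at one centre $x$, with function $g$.

Call a plus hole \emph{long} if it lies in $B(x,5\e)$, has a tag in $B(x,\e)$ and reaches $A(x;4\e,5\e)$. Let $\xi$ be the maximum of $\sum_H(\e+|U_H(g)|)$ over families of long holes with disjoint interiors. The facing cluster of a long hole crosses $A(x;2\e,3\e)$, and distinct holes have distinct facing clusters. The event that $H$ is a hole depends only on the spins on and inside $H$. Given this event, the number of disjoint minus crossings outside $H$ therefore has mean at most $C$. By Cauchy--Schwarz and \eqref{bessel},
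\begin{equation}\label{xi}
\EE\xi^2\le C\,\EE\sum_{H\text{ long}}(\e+|U_H(g)|)^2\le C\e^2 .
\end{equation}

Call a circuit $P$ \emph{shielded} if $A(x;2\e,3\e)$ contains a circuit $\Sigma$ around $x$ all of whose vertices strictly to the right of $P$ are minus. Condition on the spins outside the discs $B(x_i,6\e)$ and on $P$ being plus. Being shielded and having no plus bypass are then both decreasing events. By Harris's inequality and Lemma \ref{rsw}, it suffices, at the cost of a constant factor, to bound the sum over rims shielded at every centre.

Raise the spins $\sigma$ in $A(x;4\e,5\e)$, independently of all other spins, to obtain $\sigma^+$ having a plus circuit $\Sigma'$ there. The law of $\sigma^+$ has density at most $C$. Among the plus vertices of $\sigma^+$ on or inside $\Sigma'$, let $\mathcal K$ be the maximal $2$-connected subgraph containing $\Sigma'$.

Let $P$ be a shielded rim of $\sigma$ occurring in the sum. It leaves $B(x,6\e)$, so its arcs inside $\Sigma'$ belong to $\mathcal K$. Each tag of $P$ in $B(x,\e)$ is therefore a tag of a hole $H$ of $\sigma^+$ bounding a face of $\mathcal K$, and this face lies to the right of $P$. We make two observations.
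\begin{itemize}
\item $H$ is long. Otherwise it is plus in $\sigma$ and shares an edge with $P$. Since $P$ has no plus bypass, $H=P$, which is impossible.
\item Every tag of $H$ in $B(x,\e)$ is a tag of $P$. Otherwise, follow $H$ in both directions from the edge of that tag until it meets $P$. The interior of this arc cannot meet $\Sigma$. So the arc is plus in $\sigma$, and it is a bypass of $P$.
\end{itemize}
Thus $U_P(g)$ is the sum of $U_H(g)$ over a nonempty set of long holes. Different shielded rims use different faces of $\mathcal K$. Hence the sum of $\e+|U_P(g)|$ over shielded rims is at most $\xi(\sigma^+)$. The variables $\xi(\sigma^+)$ at different centres are independent of each other and of $\mathcal A$, so \eqref{xi} gives the result.
\end{proof}

In particular, for fixed $\e$ the expected number of rims of diameter greater than $12\e$ meeting a bounded set stays bounded.

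Let $\mathcal A_x$ be the event that $A(x;14\e,1/20)$ is crossed by two distinct plus clusters of that annulus. The next proof adapts the four-arm arguments of Garban \cite[Appendix B]{SS} and of van den Berg and Nolin \cite{BN}.

\begin{Lemma}\label{four}
For bounded $S$, we have $\sum_{x\in S\cap\e\mathbb Z^2}\PP(\mathcal A_x)\le C_S\,\e^{c-1}$.
\end{Lemma}

\begin{proof}
We may restrict the sum to points $x\in B(y,1/200)$ whose discs $B(x,17\e)$ are disjoint. Let $N$ be the number of plus clusters of $W=B(y,1/40)$ that join $B(y,1/80)$ to the boundary of $W$. Then $\EE N^2\le C$. Changing spins in $B(x,17\e)$ from minus to plus can merge counted clusters, but cannot create one.

Let $E^\pm_x$ be the event that $A(x;15\e,16\e)$ contains a plus, respectively minus, circuit around $x$. Raising and lowering the spins in this annulus gives $\sigma^-\le\sigma\le\sigma^+$, where $\sigma^\pm$ has the law conditioned on $E_x^\pm$. On $\mathcal A_x$, the outer parts of the two crossings are disconnected in $\sigma^-$ and connected in $\sigma^+$. So $N(\sigma^-)-N(\sigma^+)\ge\mathbf 1_{\mathcal A_x}$. With $X_x=\mathbf 1_{E^-_x}-\mathbf 1_{E^+_x}$, this gives $\EE[NX_x]\ge c\,\PP(\mathcal A_x)$.

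Determine $N$ by exploring the plus clusters of the boundary of $W$, revealing a whole disc $B(x,17\e)$ as soon as one of its spins is needed. Let $Y_x$ indicate that this disc is revealed. Then $\EE Y_x\le C\e^c$, and $\EE[NX_x]=\EE[NX_xY_x]$ because $X_x$ is centred. Taken in order of revelation, the $X_xY_x$ are martingale differences. By Cauchy--Schwarz,
$$\sum_x\EE[NX_x]\le C\Big(\sum_x\EE Y_x\Big)^{1/2}\le C\e^{c/2-1}.\qedhere$$
\end{proof}

Define the total
$$T(\chi)=\sum_{P\text{ plus rim},\ \diam P>12\e}U_P(\chi).$$

\begin{Lemma}\label{local}
Let $|\chi|\le1$ have bounded support. Couple two regular environments with fair spins so that graphs and spins agree within distance $1/15$ of the support of $\chi$. Then their totals satisfy $\EE|T(\chi)-T'(\chi)|\le C_\chi\e^c$.
\end{Lemma}

\begin{proof}
Cut $\chi$ into pieces $\chi_x$ supported in squares of side $\e$ centred at $x\in\e\mathbb Z^2$. Suppose $T(\chi_x)\ne T'(\chi_x)$. Then some tag in this square has a plus rim $P$ of diameter at most $12\e$ in one configuration, while $P$ has a plus bypass in the other.

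Every such bypass leaves $B(x,1/20)$. Its two end segments cross $A(x;14\e,1/20)$. They are not joined by a plus path in that annulus, since this would give a bypass in both configurations. So $\mathcal A_x$ occurs. By Lemma \ref{loc}, $\EE|T(\chi_x)-T'(\chi_x)|\le C\e\,\PP(\mathcal A_x)$. Now sum over $x$ and use Lemma \ref{four}.
\end{proof}

\subsection{Resampling}

Write $X\approx X'$ if $X-X'\to0$ in $\PP$-probability as $n\to\infty$ and then $\e\to0$. Let $\chi$ be the indicator of $M[-7,h+7]$.

\begin{Lemma}\label{flat}
On the cylinder, let $\sigma'$ be obtained from $\sigma$ by independently resampling the spins in $M[-5,h+5]$. Then $T(\chi)(\sigma)\approx T(\chi)(\sigma')$.
\end{Lemma}

\begin{proof}
It suffices to resample a single square of side $1/100$, with centre $x$. Write $\Delta(\cdot)$ for the resulting change in $T(\cdot)$, and let $\chi_1$ be the indicator of $B(x,1/10)$. Take a planar environment that agrees with the cylinder in $B(x,1/4)$, use the same spins there before and after resampling, and write $\tilde\Delta$ for the change in the plane. Let $\chi_R$ be the indicator of $B(x,2R)$, with $R>1$ fixed. Lemma \ref{local} gives
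$$\Delta(\chi)\approx\Delta(\chi_1)\approx\tilde\Delta(\chi_1)\approx\tilde\Delta(\chi_R).$$
With probability at least $1-CR^{-c}$, the planar annulus $A(x;1,R)$ contains a minus circuit around $x$. The plus rims outside this circuit are unaffected by the resampling. Those inside have $U_P(\chi_R)=U_P(1)$. The ones of diameter greater than $12\e$ have bounded expected number, so their sum tends to zero in probability by \eqref{closed}, both before and after resampling. Since $R$ is arbitrary, $\Delta(\chi)\approx0$.
\end{proof}

\begin{Lemma}\label{small}
On the cylinder, $\EE\sum_P|U_P(1)|^2\to0$, where the sum is over the non-microscopic rims of diameter at most $1/10$ in $M[-8,h+8]$.
\end{Lemma}

\begin{proof}
It suffices to consider plus rims $P\subset B(x,1/9)$ for finitely many $x$. Condition on the spins in $B(x,1/8)$. They decide whether $P$ is plus and whether the interface through a given tag has diameter at most $k_n/n$. If $P$ is a rim, it has no plus bypass in $B(x,1/4)$. By Harris's inequality, adding a minus circuit in $A(x;1/6,1/5)$ costs only a constant factor. This makes $P$ a rim of the planar environment, with its interface inside that circuit. Now apply \eqref{closed}.
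\end{proof}

\subsection{Large rims on the cylinder}

Call a rim \emph{large} if its diameter exceeds $1/10$. An essential circuit is \emph{lower} if its right side is below it, and \emph{upper} otherwise. Let $w(P)$ be the probability that $P$ is a plus rim.

An \emph{admissible family} $\mathcal P$ consists of circuits in $M[-3,h+3]$. It is either a single contractible circuit of diameter greater than $1/10$, or a lower circuit together with a disjoint upper circuit above it. Put $w(\mathcal P)=\prod_{P\in\mathcal P}w(P)$ and $U_{\mathcal P}=\sum_{P\in\mathcal P}U_P(1)$. Note that $U_{\mathcal P}$ depends only on the circuits and the environment.

\begin{Lemma}\label{iso}
For every $\theta>0$, we have $\sum_{\mathcal P}w(\mathcal P)\mathbf 1\{|U_{\mathcal P}|>\theta\}\to0$.
\end{Lemma}

\begin{proof}
Fix $\mathcal P$. Call the vertices strictly to the right of a member of $\mathcal P$ the \emph{minus region}. Call the other vertices off $\mathcal P$ the \emph{plus region}. Both ends of the cylinder lie in a region of the same sign $\kappa$.

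Cover $M[-7,h+7]$ by finitely many discs $B(y,1/200)$. With $\sigma,\sigma'$ as in Lemma \ref{flat}, let $E(\mathcal P)$ be the event that the members of $\mathcal P$ are plus rims of $\sigma$ and that every $A(y;1/100,1/50)$ contains circuits around $y$ of the following three kinds:
\begin{itemize}
\item[(i)] one whose vertices in the minus region are minus in $\sigma$;
\item[(ii)] one whose vertices in the plus region are plus in $\sigma$;
\item[(iii)] one that has spin $\kappa$ in $\sigma'$.
\end{itemize}
Condition on the members of $\mathcal P$ being plus in $\sigma$. Order each remaining spin of $\sigma$ according to the sign of its region, and order the resampled spins according to $\kappa$. All the remaining requirements are then increasing. The two members of a pair are rims independently. So Harris's inequality gives $\PP(E(\mathcal P))\ge c_h\,w(\mathcal P)$, with $c_h>0$ independent of $\mathcal P$, $n$ and $\e$.

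We claim that on $E(\mathcal P)$ every large plus rim $P^*$ of $\sigma$ meeting $M[-7,h+7]$ belongs to $\mathcal P$. Suppose first that $P^*$ has a vertex in the minus region. Since members of $\mathcal P$ have no plus bypass, all but at most one of its vertices are in that region. But $P^*$ meets a circuit of kind (i) in at least two vertices, a contradiction. So $P^*$ avoids the minus region. If its facing cluster lies in the minus region, then $P^*$ shares a tag with a member of $\mathcal P$ and equals it. Otherwise the facing cluster lies in the plus region and crosses a circuit of kind (ii), again a contradiction.

The claim shows that the events $E(\mathcal P)$ are disjoint. In the same way, (iii) shows that $\sigma'$ has no large plus rim meeting $M[-7,h+7]$.

On $E(\mathcal P)$, the monochromatic circuits prevent any interface of $\sigma$ or $\sigma'$ from crossing $M[-7,-5]$ or $M[h+5,h+7]$. Interfaces that avoid the resampled spins are common to $\sigma$ and $\sigma'$. The rims of the other interfaces satisfy $U_P(\chi)=U_P(1)$. Hence
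$$|U_{\mathcal P}|\le|T(\chi)(\sigma)-T(\chi)(\sigma')|+\sum|U_P(1)|,$$
where the sum is over the rims of $\sigma$ and of $\sigma'$ in $M[-8,h+8]$ with diameter in $(12\e,1/10]$. The right side does not depend on $\mathcal P$, and it is $\approx0$ by Lemmas \ref{loc}, \ref{flat} and \ref{small}. The probability that it exceeds $\theta$ is at least $c_h$ times the sum in the statement, and that sum does not involve $\e$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{null}]
Let $M=M[0,h]$, and say that a rim is \emph{in} $M$ if all its tags are.

\emph{Step 1: choice of $\ell$.} Put $u_P=(U^z_P(1),U_P^{\bar z}(1))\in\mathbb C^2$. The lower circuits in $M[-3,-2]$ have total $w$-mass at least $c$, by Lemma \ref{rsw} and the third fact about rims. The same holds for the upper circuits in $M[h+2,h+3]$.

Pick one circuit of each kind, $P_-$ and $P_+$, with probabilities proportional to $w$. By Lemma \ref{iso} and Markov's inequality, some choice has $u_{P_-}+u_{P_+}=o(1)$ and satisfies the following, for all large circuits $P$ in $M$ outside a set of $w$-mass $o(1)$:
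$$u_P=\begin{cases}o(1)&\text{if $P$ is contractible},\\ -u_{P_+}+o(1)&\text{if $P$ is lower},\\ -u_{P_-}+o(1)&\text{if $P$ is upper}.\end{cases}$$
Choose $\ell=\ell_n$ of norm one with $U^\ell_{P_+}(1)=0$. By spin symmetry, for every $\theta>0$,
\begin{equation}\label{prob}
\EE\,\#\{P\text{ large rim in }M:\ |U_P(1)|>\theta\}\to0 .
\end{equation}

\emph{Step 2: large rims in $M$.} Partition $M$ into $J=h\e^{-2}$ squares $S$ of side $\e$. For a large rim $P$ in $M$, let $y_P$ be the maximum of $|U_P(\mathbf 1_S)|$. Let $y_P'$ be the maximum over the squares at distance more than $14\e$ from a maximizing square. Then $|U_P(1)|\le Cy_P+Jy'_P$.

A large rim through $S$ gives a monochromatic path from distance $7\e$ of $S$ to distance $1/30$. So Lemma \ref{loc} with $k=1$ gives $\EE\sum_Py_P^2\le Ch\e^c$. With $k=2$ it gives $\EE\sum_P(y'_P)^4\le CJ^2$. The expected number of large rims in $M$ is at most $Ch$. Splitting according to whether $|U_P(1)|>\theta$, and using Cauchy--Schwarz with \eqref{prob}, we obtain
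$$\limsup_n\EE\sum_{P\text{ large, in }M}|U_P(1)|^2\le Ch(\theta^2+\e^c).$$
Since $\theta$ and $\e$ are arbitrary, the left side is zero.

\emph{Step 3: rims not in $M$.} Let $M_i=M[i,i+1]$, and let $d_i$ be its distance from the complement of $M$. Then
$$\EE\sum_{P\text{ not in }M}|U_P(\mathbf 1_{M_i})|^2\le Ce^{-cd_i}.$$
For $d_i\le2$ this follows from \eqref{bessel}. Otherwise apply Lemma \ref{loc} with $\e$ fixed and $\mathcal A$ the event that a monochromatic path crosses a band of height $d_i-1$ between $M_i$ and the complement of $M$. By Minkowski's inequality, $\EE\sum_{P\text{ not in }M}|U_P(\mathbf 1_M)|^2\le C$, with $C$ independent of $h$.

\emph{Conclusion.} Apply \eqref{defect} with $g=\mathbf 1_M$. The convergence is uniform on the unit sphere of $\mathcal L$, because both sides are Hermitian forms. Steps 2 and 3 and Lemma \ref{small} give $hD(\ell_n)\le C+o(1)$. So the least eigenvalue of $D$ is at most $C/h$ for every $h$.
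\end{proof}

\section{Proofs of Theorems \ref{cardy}--\ref{general} and Corollary \ref{rc}}\label{proofs}

Fix $\ell\ne0$ with $D(\ell)=0$, and let $\mathbb D$ be the unit disc. We allow rough domains, since they are needed for Theorem \ref{sle}.

\begin{Proposition}\label{obs}
The map $\ell$ is invertible. Moreover, consider a regular sequence of environments satisfying \eqref{defect} for all $g$ supported in an open set $O$. Let $Q_n$ be uniformly bounded discrete quads that are unions of clusters. Suppose that conformal maps $\phi_n:\mathbb D\to\ell(Q_n)$ converge locally uniformly to a conformal map with image in $\ell(O)$, and that the preimages of the marks converge to four distinct points. Then
$$\PP(\Cr(Q_n))-\Ca(\ell(Q_n))\to0 .$$
\end{Proposition}

\begin{proof}
If $\ell$ is not invertible, run the argument below with $\phi_n$ mapping onto $Q_n$ itself. We will reach a contradiction at the end.

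We measure distances in $\mathbb D$ through $\phi_n$, and use two standard facts \cite[Chapter 2]{Pom}, both uniform in $n$. First, a connected subset of $Q_n$ of small Euclidean diameter has small diameter in $\mathbb D$. Second, by Wolff's lemma, any small ball in $\overline{\mathbb D}$ is cut off by a small circle or circular arc whose image is short. Together with Lemma \ref{rsw} they give:
\begin{itemize}
\item[($*$)] For $d>0$, the probability that a monochromatic path joins a given ball of radius $\e$ in $\overline{\mathbb D}$ to distance $d$ tends to zero, uniformly in the ball, as $n\to\infty$ and then $\e\to0$.
\end{itemize}

\emph{The observable.} The marks $x_1,x_3,x_4$ cut the boundary into arcs $A_0,A_1,A_2$. Outside each $A_j$ place a new vertex $v_j$ with a fair spin, adjacent to the hexagons along $A_j$. The three new vertices form a face $u$, and we label them so that side $j$ of $u$ is opposite $v_j$. Contract clusters and erase loops and parallel edges as before, always keeping the side that contains $u$. By the first fact, every erased piece has diameter $o(1)$ in $\mathbb D$. We obtain a simple triangulated sphere that agrees with $G$ on compact subsets of the limit domain.

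With probability $1/4$, the spin of $v_j$ differs from the spins of the other two new vertices. Then $u$ is a tag of a rim $P$ through $v_{j+1}v_{j+2}$, and $Z_u(P)=\tau^j$. Let $h_j(t)$ be the conditional probability that the face $t$ is on the left of this rim. Put $F=\sum_j\tau^jh_j$. This is Smirnov's observable \cite{Sm01}.

If $P$ separates two nearby faces, then $P$ and its facing cluster join that place to all three arcs, one of which is far away. By ($*$), the $h_j$ converge uniformly along a subsequence to continuous functions on $\overline{\mathbb D}$.

Let $t$ be a face containing $v_j$, other than $u$. Then $h_j(t)=0$. Since $P$ has no bypass, $h_{j+1}(t)$ is the probability of a crossing from $A_{j+2}$ to the part of $A_j$ between $t$ and $A_{j+1}$. Likewise, $h_{j+2}(t)$ is the probability of the dual crossing. Erased pieces change these probabilities by $o(1)$, by ($*$). So in the limit $h_{j+1}+h_{j+2}=1$ on $A_j$. Thus $F$ maps $A_j$ into the segment $[\tau^{j+1},\tau^{j+2}]$, and the barycentric coordinates of $F(x_2)$ are the limits of $\PP(\Cr(Q_n))$ and of its complement.

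\emph{Holomorphicity.} Let $g$ be smooth and compactly supported in the limit domain. Let $V_P(g)$ be the sum of $g(x_t)d_{t,j}$ over the tags $t$ of $P$, where $j$ is the side of $t$ on $P$. By \eqref{split},
$$\EE\sum_PZ_u(P)V_P(g)=\EE\sum_PZ_u(P)U^\ell_P(g)+\EE\sum_PZ_u(P)\overline{U^{\bar\ell}_P(\bar g)}.$$
The last term is zero by Theorem \ref{orth}. The middle term involves only non-microscopic rims. It tends to zero by Cauchy--Schwarz, \eqref{defect} and $D(\ell)=0$.

On the other hand, $V_P(g)$ differs from $\int_Pg\,d\ell$ by at most $C_g\sum|\partial t|^2$, summed over the tags near the support of $g$. For the rim tagged by $u$ this error has mean $o(1)$, since by Lemma \ref{rsw} each such face is a tag with probability $o(1)$. Stokes' theorem on the left side of $P$ now gives, in the limit,
$$\int F\,dg\wedge d\ell=0\qquad\text{for all such }g.$$

Suppose $\ell$ is not invertible. Then $F$ is constant along segments parallel to its kernel. Take the domain to be a disc in which a diameter in this direction joins $A_1\cap A_2$ to the interior of $A_0$. At one end of the diameter $F=1$, and at the other $F\in[\tau,\tau^2]$, a contradiction.

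So $\ell$ is invertible, and by Weyl's lemma $F$ is holomorphic in the coordinate $\ell$. By the argument principle and the boundary values, $F$ maps $\mathbb D$ conformally onto the triangle with vertices $1,\tau,\tau^2$. Its value at $x_2$ gives Cardy's formula along every convergent subsequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
By the Schoenflies theorem, $Q=\psi([0,1]^2)$ for a homeomorphism $\psi$ of the plane, with the vertical sides mapped to $x_1x_2$ and $x_3x_4$. Let $Q^\e=\psi([-\e,1+\e]\times[\e,1-\e])$. Let $Q_n^\e$ be the union of the clusters meeting $Q^\e$, with holes filled and marks chosen near the corners. Proposition \ref{obs} applies to $Q_n^\e$. For large $n$, the event $\Cr(Q_n^\e)$ implies $\Cr(Q_n)$.

Let $\e\to0$. Since $\Ca$ is continuous under convergence of quads, $\liminf\PP(\Cr(Q_n))\ge\Ca(\ell(Q))$. The same bound for the dual minus crossing gives the limit.

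If the law of $\eta$ is invariant under the rotation $\rho$ by $2\pi/3$, then $\ell\rho\ell^{-1}$ preserves the modulus of every quad. Having determinant one, it is a rotation. So the preimage of the unit circle under $\ell$ is a $\rho$-invariant ellipse, that is, a circle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cardy}]
For $\nu_{p,q}$, apply Theorem \ref{general}. Extend the free configuration in $Q_n$ by closed bonds, and couple it with $\nu_{p,q}$ as described after Theorem \ref{drt}. It is regular and satisfies \eqref{defect} in the interior of $Q$. Since $Q_n$ is now a union of clusters, Proposition \ref{obs} applies directly.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sle}]
\emph{Tightness.} We use the theorem of Kemppainen and Smirnov \cite[Section 1]{KS}. Call a crossing of an annulus \emph{unforced} if it takes place in a component of the annulus, within the slit domain, that does not separate the tip from the target. Suppose that at every stopping time, the conditional probability of an unforced crossing of any annulus of some fixed ratio is at most $1/2$. Then the curves are tight, their subsequential limits are Loewner curves, and the driving functions converge jointly with the curves.

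Such a component touches boundary spins of only one sign, and crossing it requires a path of the opposite sign. By the Markov property and FKG, the probability in question is at most twice that of a plus crossing of the annulus under plus boundary conditions. This is below $1/2$ for a large enough ratio, by Theorem \ref{drt} and Lemma \ref{rsw}.

\emph{A martingale.} In the Edwards--Sokal coupling, call the FK clusters attached to the boundary \emph{frozen}. By Theorem \ref{drt} they have diameter $o(1)$ with high probability. Given the frozen clusters, the other bonds follow a free random-cluster measure, and the other clusters have independent fair spins. As in the previous proof, these bonds form a regular environment satisfying \eqref{defect} in $\Omega$. We condition on all bonds.

Map $(\Omega_n;a_n,b_n)$ to $(\mathbb H;0,\infty)$ by convergent conformal maps, with the plus arc sent to the negative axis. Let $g_t$ be the Loewner maps and $W_t$ the driving function. Stop when $t$ or $|W_t|$ reaches $N$, and take $R$ much larger than $N$. Let $Q_n^0$ be the component of unfrozen hexagons containing the preimage of $iR$, marked near $-R,0,2R,\infty$.

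Exploring the interface up to time $t$ reveals only the clusters adjacent to it. Let $Q_n^t$ be the component of unrevealed hexagons of $Q_n^0$ containing the same point. Mark it as before, but replace the mark near $0$ by the point near the tip where plus and minus boundary spins meet. Given the exploration, $\Cr(Q_n^0)$ is equivalent to $\Cr(Q_n^t)$, and the clusters in $Q^t_n$ still have independent fair spins. So $\PP(\Cr(Q_n^t))$ is a martingale.

The domain $Q_n^t$ arises from the slit domain by removing sets of diameter $o(1)$ attached to its boundary. The two therefore have the same limits in the sense of Proposition \ref{obs}, marks included. That proposition applies to every sequence of such domains, so by compactness it applies uniformly. Hence, for every subsequential limit, the stopped process
$$\Psi\Big(\frac{W_t-g_t(-R)}{g_t(2R)-g_t(-R)}\Big),\qquad \Psi(x)=\int_0^x(s(1-s))^{-2/3}\,ds,$$
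is a martingale.

\emph{Identification.} We conclude in the standard way. Since $g_t(z)=z+2t/z+O(z^{-2})$, this martingale equals
$$\Psi(\tfrac13)+\frac{\Psi'(\frac13)}{3R}\,W_t+\frac{\Psi''(\frac13)}{18R^2}\,(W_t^2-6t)+O_N(R^{-3}),$$
and both derivatives are nonzero. Letting $R\to\infty$ shows that $W_t$ and $W_t^2-6t$ are local martingales. By L\'evy's theorem, $W/\sqrt6$ is a standard Brownian motion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rc}]
Consider the event that $A(x;1,2)$ contains a plus circuit of $G$ around $x$. At $r=1/2$ its conditional probability given $\eta$ is at least $c$. A pivotal vertex is the start of a minus path of diameter at least $1/3$. So all influences are $o(1)$, uniformly in $r\ge1/2$, by Lemma \ref{rsw} and monotonicity. By Talagrand's inequality \cite{Tal}, the probability of the event tends to one for every $r>1/2$.

Fix such an $r$, and determine the spin of each cluster by an independent mark at its first site. Call $x\in\mathbb Z^2$ \emph{good} if the above annulus contains a plus circuit and no FK cluster meeting $B(x,2)$ has diameter greater than $1$. This depends only on the bonds and marks in $B(x,4)$. By Theorem \ref{drt}, its conditional probability given everything outside $B(x,5)$ is arbitrarily close to one for large $n$. A minus cluster of diameter greater than $4$ stays at distance at least $1$ from all good points. A Peierls count gives an exponential tail for its size, and by symmetry this proves the claim for $r<1/2$.

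Whenever minus clusters have finite mean size, Borel--Cantelli shows that no minus circuit surrounds a large enough box, so an infinite plus cluster exists. For $r>1/2$ it is unique, since plus circuits surround every box. At $r=1/2$, Lemma \ref{rsw} excludes infinite clusters, so the mean size must be infinite.
\end{proof}

\end{document}
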